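\documentclass[11pt,twoside,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\pp{{\mathbb P}}
\def\ce{{\mathcal E}}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\wz{\widetilde}
\def\vp{\varphi}
\def\vr{\varrho}
\def\fm{{\mathfrak m}}
\def\hat{H^1_{\rm at}}
\def\hmax{H^1_{\max}}
\def\one{{\bf 1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf Hardy Spaces Associated with Laplacians\\ and the Parabolic Harnack Inequality
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B30; Secondary 58J35, 35K08.
\endgraf{\it Key words and phrases.} Hardy space, maximal function, atom, heat kernel,
Harnack inequality, Poincar\'e inequality.}}
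\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract.} Let $M$ be a complete non-compact weighted Riemannian manifold with a doubling
measure, and let $L$ be its Laplacian. We prove that the Hardy space defined by the maximal
function $\sup_{t>0}|e^{-tL}f|$ coincides with the atomic Hardy space of Coifman and Weiss if and
only if $M$ satisfies a parabolic Harnack inequality for some space-time scaling, which may vary
from point to point. No heat kernel bound is assumed. We also prove that the Hardy space
$H^1_L(M)$, defined by the Lusin area function, coincides with the atomic space if and only if
$M$ satisfies the Poincar\'e inequality. As applications, the maximal function characterization
of $H^1$ extends automatically to $H^p$ for some $p<1$, and its validity is invariant under
bi-Lipschitz changes of the metric.
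\end{minipage}
\end{center}

\section{Introduction}\label{s1}

By the work of Fefferman and Stein \cite{fs}, Coifman \cite{co} and Latter \cite{la}, an
integrable function on Euclidean space has an integrable heat maximal function exactly when it is
an absolutely convergent sum of atoms. Coifman and Weiss \cite{cw} took atoms as the definition of
$H^1$ on any space with a doubling measure. On a doubling manifold $M$ both descriptions make
sense. The space $\hat(M)$ depends only on the balls and their measures, while $\hmax(M)$ depends
only on the heat equation.

The two can differ, and this is one reason for the theory of Hardy spaces $H^1_L$ associated with
operators, begun by Auscher, Duong and McIntosh \cite{adm} and Duong and Yan \cite{dy}. It was
extended to all doubling manifolds in \cite{amr,hlmmy}. Jiang and Yang \cite{jy} determined the
preduals of the Banach completions of the corresponding Orlicz-Hardy spaces on Euclidean space,
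and showed that for the Laplacian these preduals are the classical ones. Deng, Duong, Sikora and
Yan \cite{ddsy} showed that for other natural operators the adapted spaces are not classical.
This leaves a basic question: when exactly does an operator give the classical Hardy space?

Sufficient conditions are well understood. Uchiyama \cite{u} proved a maximal function
characterization for H\"older continuous approximations of the identity. Under two-sided Gaussian
bounds for the heat kernel, $H^1_L=\hat$ and $\hmax=\hat$; see \cite{amr,dp}, and \cite{psy} for a
version with harmonic weights. Under a Gaussian upper bound alone, Song and Yan \cite{sy} proved
that $H^1_L=\hmax$. In the other direction, there are results for particular geometries. On
manifolds with ends, the adapted atoms must annihilate bounded harmonic functions (see Chen, Li
and Yan \cite{cly}), and on some non-doubling manifolds the various Hardy spaces are distinct
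\cite{mmvv}. We know of no earlier geometric condition that is both necessary and sufficient.

Two-sided Gaussian bounds are equivalent to the parabolic Harnack inequality, and also to doubling
together with the Poincar\'e inequality, by Grigor'yan \cite{g1} and Saloff-Coste \cite{sc}. There
are also Harnack inequalities in which time does not scale like the square of distance
\cite{bbk,bgk}. Following Kigami \cite{ki} and Barlow and Murugan \cite{bm}, all these scalings,
including those that depend on the point, are described by a quasisymmetric change of the metric.
We write (PHI) for the Harnack inequality in this general sense; see Definition \ref{d2.2}.

In this paper we answer the above question for Laplacians. On every complete non-compact doubling
manifold,
\begin{align*}
\hmax(M)=\hat(M)&\iff M\ \text{satisfies (PHI)},\\
H^1_L(M)=\hat(M)&\iff M\ \text{satisfies the Poincar\'e inequality};
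\end{align*}
see Theorems \ref{t4.2} and \ref{t4.3} below. The implications from right to left follow from the
work just cited. The converses are new, and the first is our main result. Its hypothesis is an
equivalence of two $L^1$ norms, in which no relation between time and distance appears. Its
conclusion produces such a relation, together with pointwise upper and lower bounds for the heat
kernel. It follows that the equality $\hmax=\hat$ forces positive harmonic functions to be
constant and is stable under bi-Lipschitz changes of the metric; see Corollary \ref{c4.1}.

Section \ref{s2} fixes the setting and states the known theorems that we use.

In Section \ref{s3}, we attach to each ball $B$ the time $T(B)$ that heat needs to leave it.
Equality of the Hardy spaces implies that heat cannot cross many scales at once (Proposition
\ref{p3.1}), and that atoms on $B$ decay in $L^1$ once heat has left $B$ (Lemma \ref{l3.2}). From
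these two facts we deduce that $T(B)$ grows polynomially with the radius (Theorem \ref{t3.1}).

In Section \ref{s4}, we turn $T$ into a metric, as in \cite{ki,bm}, and prove a Faber-Krahn
inequality by Maz'ya's truncation method. All the information obtained up to that point concerns
averages, and does not exclude thin channels of very fast diffusion. These are excluded in Lemma
\ref{l4.3}, using the continuity of Brownian paths. The heat kernel bounds and the main theorems
follow, and Subsection \ref{s4.3} contains examples.

We end with some notation. We write $X\ls Y$ for $X\le CY$, and $X\sim Y$ for $X\ls Y\ls X$. The
positive constants $C,c$ depend only on the constants in the hypotheses; further dependence is
shown as in $C(\eta)$. The ball $B=B(x_B,r_B)$ has dilates $KB\equiv B(x_B,Kr_B)$. For a set $E$
of finite positive measure, $\vp_E\equiv\one_E/\mu(E)$. The norm of $L^p(M,\mu)$ is
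$\|\cdot\|_p$, and $\langle\cdot,\cdot\rangle$ is the integral pairing. A {\it density} is a
nonnegative function with integral $1$.

\section{Preliminaries}\label{s2}

We describe in turn the manifolds, the Hardy spaces and the Harnack inequality considered below.

\subsection{Two assumptions on the manifold $M$}\label{s2.1}

\noindent{\bf Assumption (a).} $M$ is a connected, complete, non-compact Riemannian manifold
without boundary, $d$ is its distance, and $\mu$ is a measure with smooth positive density.

\medskip

\noindent{\bf Assumption (b).} With $V(x,r)\equiv\mu(B(x,r))$, there is a constant $C_1$ such that
$V(x,2r)\le C_1V(x,r)$ for all $x\in M$ and $r>0$.

\medskip

Both assumptions are in force throughout. They give $n\ge n'>0$ such that
\begin{equation}\label{2.1}
K^{n'}V(x,r)\ls V(x,Kr)\ls K^nV(x,r),\qquad K\ge1.
\end{equation}
Let $L$ be the nonnegative self-adjoint operator associated with the form
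$\ce(u)\equiv\int_M|\nabla u|^2\,d\mu$ on $W^{1,2}(M)$. Let $P_t\equiv e^{-tL}$, with kernel
$p_t$. Let $X_t$ be the corresponding diffusion and $\tau_U$ its exit time from $U$. Then
$P_t1=1$, and $L$ is injective because $\mu(M)=\infty$; see \cite{g2}.

We use three standard estimates. The first is the Davies-Gaffney estimate (see \cite{hlmmy}): for
$k=0,1,\dots$ and $E,F\subset M$,
\begin{equation}\label{2.2}
\|\one_F(tL)^kP_t\one_E\|_{L^2\to L^2}\le C(k)e^{-c\,d(E,F)^2/t}.
\end{equation}
Secondly, for $p\in(1,2]$, the semigroup is holomorphic and contractive on $L^p$ in the sector
$|\arg z|<\arccos(1-2/p')$, by Liskevich and Perelmuter \cite{lp}. Cauchy's formula then gives
\begin{equation}\label{2.3}
\|(tL)^kP_t\|_{L^p\to L^p}\le C(k)(p')^{k/2}.
\end{equation}
Thirdly, by smoothness, for every compact $\Gamma\subset M$, all $x,y\in\Gamma$ and all
$t,r\in(0,1]$,
\begin{equation}\label{2.4}
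p_t(x,y)\le\frac{C(\Gamma)}{V(x,\sqrt t)},\qquad
\pp_x(\tau_{B(x,r)}\le t)\le C(\Gamma)\frac t{r^2}.
\end{equation}

\subsection{The Hardy spaces}\label{s2.2}

\begin{defn}\label{d2.1}
(i) An {\it atom} on a ball $B$ is a function $a$ with $|a|\le\vp_B$ and $\int_Ma\,d\mu=0$. The
space $\hat(M)$ consists of the sums $\sum_j\lambda_ja_j$ of atoms with
$\sum_j|\lambda_j|<\infty$. Its norm $\|\cdot\|_{H^1}$ is the infimum of $\sum_j|\lambda_j|$.

(ii) Let $f^+\equiv\sup_{t>0}|P_tf|$. The space $\hmax(M)$ consists of all $f\in L^1(M)$ with
$f^+\in L^1(M)$, and has the norm $\|f^+\|_1$.

(iii) The space $H^1_L(M)$ is the completion of $\{f\in L^2(M):S_Lf\in L^1(M)\}$ in the norm
$\|S_Lf\|_1$, where
$$S_Lf(x)\equiv\left(\int_0^\infty\int_{B(x,t)}|t^2LP_{t^2}f(y)|^2
\frac{d\mu(y)\,dt}{V(x,t)\,t}\right)^{1/2}.$$
\end{defn}

The spaces in (i) and (ii) are Banach spaces continuously embedded in $L^1(M)$. So if they are
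equal as sets, their norms are equivalent. By $H^1_L(M)=\hat(M)$ we mean that
$\|S_Lf\|_1\sim\|f\|_{H^1}$ for all $f\in L^2(M)$. The dual of $\hat(M)$ is ${\rm BMO}(M)$; for
this and for the spaces $H^p_{\rm at}(M)$ with $p<1$, see \cite{cw}.

The $H^1$ norm of a difference of densities measures, roughly, the number of scales that separate
them. For a ball $B$, set
$$D_B(t)\equiv\sup_{0<s\le t}\|\vp_B-P_s\vp_B\|_{H^1}.$$

\begin{lem}\label{l2.1}
Let $B=B(x,r)$.

{\rm(i)} If $0\le g\le A\one_B$ and $m\equiv\int g\,d\mu>0$, then
$\|g-m\vp_B\|_{H^1}\ls m[1+\log(A\mu(B)/m)]$. In particular,
$\|\vp_E-\vp_B\|_{H^1}\ls1+\log(\mu(B)/\mu(E))$ for $E\subset B$.

{\rm(ii)} If $f,g$ are densities, $f$ vanishes outside $B$ and $K\ge2$, then
$$\int_{M\setminus KB}g\,d\mu\ls\frac{\|f-g\|_{H^1}}{\log K}.$$

{\rm(iii)} $D_B(t)\ls1+\log(1+t/r^2)$.
\end{lem}

\begin{proof}
In (i), the function $g-m\vp_B$ is a multiple of an atom, and the bound follows from duality and
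the John-Nirenberg inequality.

For (ii), pair $g-f$ with $\min\{\log_+(d(x,\cdot)/r),\log K\}$. This function vanishes on $B$,
equals $\log K$ outside $KB$, and has BMO norm $\ls1$ by \eqref{2.1}.

For (iii), let $s\le t$, $g\equiv P_s\vp_B\le1/\mu(B)$ and $R\equiv r+t/r$. Put
$S_0\equiv B(x,2R)$ and $S_j\equiv B(x,2^{j+1}R)\setminus B(x,2^jR)$ for $j\ge1$, and let $m_j$ be
the integral of $g$ over $S_j$. Since $R^2/s\ge R/r$, \eqref{2.2} gives
$m_j\ls(2^jR/r)^{n/2}e^{-c4^jR/r}\ls2^{-j}$ for $j\ge1$. By (i) and $\sum_jm_j=1$,
$$\|g-\vp_B\|_{H^1}\le\sum_j\|g\one_{S_j}-m_j\vp_B\|_{H^1}
\ls\sum_jm_j\left[1+j+\log\frac R{rm_j}\right]\ls1+\log\frac Rr.\qedhere$$
\end{proof}

\subsection{The parabolic Harnack inequality}\label{s2.3}

A metric $\vr$ on $M$ is {\it quasisymmetric} to $d$ if there is a homeomorphism $\zeta$ of
$[0,\infty)$ such that $\vr(x,y)/\vr(x,z)\le\zeta(d(x,y)/d(x,z))$ whenever $x\ne z$. We write
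$\wz B(x,r)$ for the balls of $\vr$ and $\wz V(x,r)$ for their measures. Each of them lies between
two concentric $d$-balls of comparable radii, and conversely (see \cite{he}). Hence $\wz V$
satisfies \eqref{2.1} with some exponents $\wz n\ge\wz n'>0$, and $\vr$ defines the same atomic
Hardy spaces as $d$.

\begin{defn}\label{d2.2}
We say that $M$ satisfies (PHI) if there are a metric $\vr$ quasisymmetric to $d$, and constants
$\beta>1$, $C>0$, $c\in(0,1)$ and $0<c_1<c_2<c_3<c_4$, such that every bounded nonnegative
solution of $\partial_tu+Lu=0$ in a cylinder $(0,c_4r^\beta)\times\wz B(x,r)$ satisfies
$$\sup_{(c_1r^\beta,c_2r^\beta)\times\wz B(x,cr)}u
\le C\inf_{(c_3r^\beta,c_4r^\beta)\times\wz B(x,cr)}u.$$
\end{defn}

The classical inequality is the case $\vr=d$, $\beta=2$. In the next two theorems, $\vr$ is
quasisymmetric to $d$ and $\beta>1$. The first is due to Barlow, Grigor'yan and Kumagai
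\cite{bgk}, and the second to Grigor'yan and Hu \cite{gh}.

\begin{thm}\label{t2.1}
The inequality in Definition \ref{d2.2} holds for $(\vr,\beta)$ if and only if
\begin{align}
p_t(x,y)&\ls\frac1{\wz V(x,t^{1/\beta})}
\exp\left(-c\left[\frac{\vr(x,y)^\beta}t\right]^{1/(\beta-1)}\right)
&&\text{for all }x,y,t,\label{2.5}\\
p_t(x,y)&\gs\frac1{\wz V(x,t^{1/\beta})}&&\text{when }\vr(x,y)\le ct^{1/\beta}.\label{2.6}
\end{align}
In this case there is $\alpha>0$ such that
\begin{equation}\label{2.7}
|p_t(x,y)-p_t(x,z)|\ls\frac{[\vr(y,z)/t^{1/\beta}]^\alpha}{\wz V(x,t^{1/\beta})}.
\end{equation}
\end{thm}

\begin{thm}\label{t2.2}
Suppose that there are $\nu,K_0>0$ such that, for all $x$ and $R$, all open sets
$U\subset\wz B(x,R)$ and all $u\in W^{1,2}_0(U)$,
\begin{equation}\label{2.8}
\|u\|_2^2\ls R^\beta\left[\frac{\mu(U)}{\wz V(x,R)}\right]^\nu\ce(u),
\end{equation}
and
\begin{equation}\label{2.9}
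\pp_x(\tau_{\wz B(x,R)}\le t)\le\frac12\quad\text{whenever }R\ge K_0t^{1/\beta}.
\end{equation}
Then \eqref{2.5} holds.
\end{thm}

We also need Uchiyama's theorem \cite[Corollary 1$'$]{u}; see also \cite{dp}.

\begin{thm}\label{t2.3}
Let $\fm$ be a quasi-metric on $M$ whose balls of radius $r$ have measure $\sim r$, and let $\gamma>0$. Let
$k(r,x,y)\ge0$ be continuous, with $k(r,x,x)\gs1/r$ and
$k(r,x,y)\ls r^{-1}[1+\fm(x,y)/r]^{-1-\gamma}$. Suppose that
$$|k(r,x,y)-k(r,x,z)|\ls\frac1r\left[\frac{\fm(y,z)}r\right]^\gamma
\left[1+\frac{\fm(x,y)}r\right]^{-1-2\gamma}$$
whenever $\fm(y,z)\le c[r+\fm(x,y)]$. Then there is $p_0<1$ such that, for $p\in(p_0,1]$ and
$f\in L^1(M)$, the $L^p$ quasi-norm of $\sup_{r>0}|\int k(r,\cdot,y)f(y)\,d\mu(y)|$ is equivalent
to the atomic $H^p$ quasi-norm of $f$ defined by $\fm$.
\end{thm}

\section{The time scale of a ball}\label{s3}

For a ball $B$, let
$$\sigma_B(t)\equiv\int_BP_t\vp_B\,d\mu$$
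be the proportion of heat that is in $B$ at time $t$. By the spectral theorem, $\sigma_B$
decreases continuously and strictly from $1$ to $0$. Since
$\|P_t\vp_B\|_2^2=\sigma_B(2t)/\mu(B)$, for every set $E$ we have
\begin{equation}\label{3.1}
\int_EP_t\vp_B\,d\mu\le\left[\sigma_B(2t)\frac{\mu(E)}{\mu(B)}\right]^{1/2}.
\end{equation}

\begin{defn}\label{d3.1}
Let $\eta_0\equiv1/(16C_1)$. The number $T(B)$ is defined by $\sigma_B(T(B))=\eta_0$, and
$T(x,r)\equiv T(B(x,r))$.
\end{defn}

\begin{lem}\label{l3.1}
We have $T(x,r)\gs r^2$. If $\Gamma$ is compact, then $T(x,r)\le C(\Gamma)r^2$ for all
$x\in\Gamma$ and all sufficiently small $r$.
\end{lem}

\begin{proof}
Let $B=B(x,r)$, and take $\one_{\frac12B}\le\chi\le\one_B$ with $|\nabla\chi|\le2/r$. By Jensen's
inequality for the spectral measure of $\chi$,
$$\mu(B)\sigma_B(t)\ge\langle P_t\chi,\chi\rangle
\ge\|\chi\|_2^2e^{-t\ce(\chi)/\|\chi\|_2^2}\ge C_1^{-1}\mu(B)e^{-4C_1t/r^2}.$$
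This gives the first claim. The second follows from \eqref{2.4} and \eqref{2.1}.
\end{proof}

\subsection{Three properties of the heat semigroup}\label{s3.1}

The Hardy spaces enter the proof only through the following properties.

\begin{itemize}
\item[(P1)] $\|P_tf\|_{H^1}\ls\|f\|_{H^1}$ for all $t>0$ and $f\in\hat(M)\cap L^2(M)$.
\item[(P2)] $\|a^+\|_1\ls1$ for all atoms $a$.
\item[(P3)] If $\sigma_B(s)\ge\eta$, then $D_B(As)\le C(\eta)(1+\log A)^4$ for all $A\ge1$.
\end{itemize}

\begin{prop}\label{p3.1}
If $\hmax(M)=\hat(M)$, then {\rm(P1)}, {\rm(P2)} and {\rm(P3)} hold.
\end{prop}

\begin{proof}
Property (P2) is immediate, and (P1) follows from $(P_tf)^+\le f^+$. In the proof of (P3),
constants may depend on $\eta$.

{\it Step 1. Short times.} Let $R_s\equiv(1+sL)^{-1}$ and
$G\equiv\{y\in B:R_s\one_B(y)\ge\eta/2\}$. Since $(1+\lambda)^{-1}\ge e^{-\lambda}$, we have
$\int_BR_s\one_B\,d\mu\ge\eta\mu(B)$, and hence $\mu(G)\ge\eta\mu(B)/2$. Put $f\equiv\vp_G$. Then
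$f\ls R_s\vp_B$. As $P_tR_s\vp_B\le e^{t/s}R_s\vp_B$, it follows that
\begin{equation}\label{3.2}
\Big\|\sup_{0<t\le2s}P_tf\Big\|_1\ls1.
\end{equation}
Let $N(\tau)\equiv1+\sup_{t\le\tau}\|f-P_tf\|_{H^1}$. By (P1) and Lemma \ref{l2.1}(i),
$|N(\tau)-D_B(\tau)|\ls1$, so it suffices to estimate $N$. By Lemma \ref{l2.1}(iii), for fixed $B$
we have $N(\tau)=O(\log\tau)$ as $\tau\to\infty$.

{\it Step 2. A sublinear estimate.} We claim that, for $0<h\le\tau$,
\begin{equation}\label{3.3}
\Big\|\sup_{\tau\le t\le2\tau}|P_tf-P_{t+h}f|\Big\|_1\ls(h/\tau)^{1/2}N(3\tau)^{3/4}.
\end{equation}
Let $S_0\equiv4B$ and $S_i\equiv2^{2^{i+1}}B\setminus2^{2^i}B$ for $i\ge1$. Fix $i$, and regard
$\Phi(t)\equiv\one_{S_i}P_tf$ as an $L^1$-valued function on $I\equiv[\tau,3\tau]$. By Lemma
\ref{l2.1}(ii),
$$\sup_I\|\Phi\|_1\ls m_i\equiv\min\{1,2^{-i}N(3\tau)\}.$$
Choose $p$ with $p'=2^{i+1}$. By \eqref{2.1},
$\mu(S_i)^{1/p'}\|f\|_p\ls[\mu(S_i)/\mu(B)]^{1/p'}\ls1$. So H\"older's inequality and \eqref{2.3}
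give $\sup_I\|\Phi^{(16)}\|_1\ls(2^{i/2}/\tau)^{16}$. The Landau-Kolmogorov inequality says that,
for $0<\lambda\le\tau$ and $j=1,2$,
$$\sup_I\|\Phi^{(j)}\|_1\ls\lambda^{-j}\sup_I\|\Phi\|_1+\lambda^{16-j}\sup_I\|\Phi^{(16)}\|_1.$$
Taking $\lambda=\tau2^{-i/2}m_i^{1/16}$, we get
$\sup_I\|\Phi^{(j)}\|_1\ls(2^{i/2}/\tau)^jm_i^{7/8}$.

For $t\in[\tau,2\tau]$, the function $|\Phi(t)-\Phi(t+h)|$ is bounded pointwise both by
$\int_I|\Phi'|$ and by $h|\Phi'(\tau)|+h\int_I|\Phi''|$. Thus the contribution of $S_i$ to the left
side of \eqref{3.3} is at most a constant times
$$\min\{2^{i/2},2^ih/\tau\}\,m_i^{7/8}\le(h/\tau)^{1/2}2^{3i/4}m_i^{7/8}.$$
Summing over $i$ gives \eqref{3.3}.

{\it Step 3. Absorption.} By \eqref{3.3}, for $0<h\le\tau$,
$$\Big\|\sup_{t\ge\tau}|P_tf-P_{t+h}f|\Big\|_1\ls
Z(\tau)\equiv\sum_{j\ge0}2^{-j/2}N(2^{j+2}\tau)^{3/4}.$$
Apply the inequality $\|g\|_{H^1}\ls\|g^+\|_1$ to $g=P_\tau f-P_{\tau+h}f$. This gives
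$N(2\tau)\le N(\tau)+CZ(\tau)$. Applied to $g=f-P_hf$ with $h\le s$, and combined with
\eqref{3.2}, it gives $N(s)\ls Z(s)$.

The number $Q\equiv\sup_{k\ge0}(k+1)^{-4}N(2^ks)$ is finite by Step 1, and
$Z(2^is)\ls Q^{3/4}(i+1)^3$. Hence
$$N(2^ks)\ls\sum_{i=0}^kZ(2^is)\ls Q^{3/4}(k+1)^4.$$
So $Q\ls Q^{3/4}$, that is, $Q\ls1$. This proves (P3).
\end{proof}

\begin{prop}\label{p3.2}
If $H^1_L(M)=\hat(M)$, then {\rm(P1)}, {\rm(P2)} and {\rm(P3)} hold, and $T(x,r)\sim r^2$.
\end{prop}

\begin{proof}
The operators $P_t$ are uniformly bounded on $H^1_L(M)$ (see \cite{amr,dl}), which gives (P1).

Fix an integer $k>n/4$. By \cite{hlmmy}, each $f\in H^1_L(M)\cap L^2(M)$ is an $L^2$-convergent sum
$\sum_j\lambda_j\alpha_j$ with $\sum_j|\lambda_j|\ls\|S_Lf\|_1$. Here each $\alpha_j$ is a function
$\alpha=L^kb$ such that $\alpha$ and $b$ are supported in a ball $B_0$ of radius $r_0$ and
$\|\alpha\|_2+r_0^{-2k}\|b\|_2\ls\mu(B_0)^{-1/2}$.

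Stein's maximal theorem on $L^2$ \cite{st} gives $\|\alpha^+\|_{L^1(2B_0)}\ls1$. Outside $B_0$ we
have $\alpha^+\le\int_0^\infty|L^{k+1}P_tb|\,dt$. So, by \eqref{2.2}, the $L^2$ norm of $\alpha^+$
on $2^{j+1}B_0\setminus2^jB_0$ is $\ls4^{-jk}\mu(B_0)^{-1/2}$ for $j\ge1$. Thus
$\|\alpha^+\|_1\ls1$, and (P2) follows.

Now let $B=B(x,r)$, $t\ge r^2$ and $B^\ast\equiv B(x,\sqrt t)$. By \eqref{2.2} and \eqref{2.1},
$$\|P_t\alpha\|_{L^2(B^\ast)}\ls\min\{1,(r_0^2/t)^k\}\mu(B_0)^{-1/2}
e^{-c\,d(B_0,B^\ast)^2/t}\ls\mu(B^\ast)^{-1/2}.$$
Decomposing $f=\vp_B-\vp_{B^\ast}$ and using Lemma \ref{l2.1}(i), we obtain
$$\sigma_B(t)\le\mu(B)^{1/2}\|P_t\vp_B\|_{L^2(B^\ast)}
\ls(r/\sqrt t)^{n'/2}[1+\log(\sqrt t/r)].$$
Therefore $\sigma_B(s)\ge\eta$ implies $s\le C(\eta)r^2$. Now (P3) follows from Lemma
\ref{l2.1}(iii), and $T(x,r)\sim r^2$ from Lemma \ref{l3.1}.
\end{proof}

\subsection{Decay of atoms}\label{s3.2}

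From here to the end of Subsection \ref{s4.1}, we assume (P1), (P2) and (P3). By (P3) and Lemma
\ref{l2.1}(ii), for $K\ge2$,
\begin{equation}\label{3.4}
\sigma_B(t)\ge\eta\quad\Longrightarrow\quad
\int_{M\setminus KB}P_t\vp_B\,d\mu\le\frac{C(\eta)}{\log K}.
\end{equation}

\begin{lem}\label{l3.2}
For every $\varepsilon>0$ there is $\eta>0$ such that $\|P_ta\|_1\le\varepsilon$ whenever $a$ is
an atom on $B$ and $\sigma_B(t)\le\eta$.
\end{lem}

\begin{proof}
We choose $1/2=\eta_1>\eta_2>\cdots$ and $2\le K_1<K_2<\cdots$ inductively, independently of $B$.
Let $t_j$ be given by $\sigma_B(t_j)=\eta_j$. By \eqref{3.4}, we can choose $K_j$ so that
$P_{t_j}\vp_B$ has mass at most $\varepsilon/4$ outside $K_jB$. By \eqref{3.1}, we can then choose
$\eta_{j+1}$ so that $P_{t_{j+1}}\vp_B$ has mass at most $\varepsilon/4$ in $K_jB$.

The sets $E_1\equiv K_1B$ and $E_j\equiv K_jB\setminus K_{j-1}B$ are disjoint. Also
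$|P_ta|\le P_t\vp_B$, and $\|P_ta\|_1$ is nonincreasing in $t$. So, for $t\ge t_J$,
$$\|a^+\|_1\ge\sum_{j=1}^J\int_{E_j}|P_{t_j}a|\,d\mu\ge J\left(\|P_ta\|_1-\frac\varepsilon2\right).$$
By (P2), it suffices to take $J$ large and $\eta=\eta_J$.
\end{proof}

The next lemma is our substitute for a Poincar\'e inequality.

\begin{lem}\label{l3.3}
For every $\kappa\in(0,1)$ there is $\eta(\kappa)>0$ with the following property. Let
$0\le u\in W^{1,2}(M)$, $0\le a<b$ and $t>0$. Let $B_i$ be balls with
$\sigma_{B_i}(t)\le\eta(\kappa)$. Suppose that $B_i$ contains sets $F_i\subset\{u\ge b\}$ and
$G_i\subset\{u\le a\}$, each of measure at least $\kappa\mu(B_i)$, and that the sets
$F_i\cup G_i$ are pairwise disjoint. Then
$$(b-a)^2\sum_i\mu(B_i)\le\frac{4t}{\kappa^2}\int_{\{a<u<b\}}|\nabla u|^2\,d\mu.$$
\end{lem}

\begin{proof}
Let $\eta(\kappa)$ be given by Lemma \ref{l3.2} with $\varepsilon=\kappa/2$, and put
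$v\equiv\min\{(u-a)_+/(b-a),1\}$. The function $a_i\equiv\kappa(\vp_{F_i}-\vp_{G_i})$ is an atom
on $B_i$. We have $\langle a_i,v\rangle=\kappa$ and $|\langle a_i,P_tv\rangle|\le\kappa/2$. Hence
$$\int_{F_i\cup G_i}|v-P_tv|\,d\mu\ge\frac\kappa2\mu(B_i).$$
By the Cauchy-Schwarz inequality and the spectral theorem,
$\frac14\kappa^2\sum_i\mu(B_i)\le\|v-P_tv\|_2^2\le t\ce(v)$.
\end{proof}

\subsection{Growth of the time scale}\label{s3.3}

We first show that, once heat has left a ball, it cannot linger nearby.

\begin{lem}\label{l3.4}
For every $\eta>0$ there is $A(\eta)$ such that $\sigma_B(A(\eta)T(B))\le\eta$ for all balls $B$.
\end{lem}

\begin{proof}
Let $B=B(x,r)$ and $T=T(B)$, and suppose that $\sigma_B(AT)>\eta$ with $A>4$. We bound $A$ in terms
of $\eta$. By \eqref{3.4}, there is $K=K(\eta)>2$ such that $P_t\vp_B$ has mass at most $1/4$
outside $KB$ for all $t\le AT$. By \eqref{3.1} and the choice of $\eta_0$, it has mass at most
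$1/4$ in $2B$ for all $t\ge T$.

Let $Z\equiv KB\setminus2B$. Since $\int_0^\infty\ce(P_tg)\,dt\le\|g\|_2^2/2$ for $g\in L^2(M)$,
there is $t\in[T,AT/2]$ for which $v\equiv\min\{P_t\one_B,P_t\one_Z\}$ satisfies
\begin{equation}\label{3.8}
t\ce(v)\le t\ce(P_t\one_B)+t\ce(P_t\one_Z)\le\frac{\mu(KB)}{\log(A/2)}.
\end{equation}
We have $0\le v\le1$ and
$$\mu(B)\ge\int_Mv\,d\mu\ge\langle P_t\one_B,P_t\one_Z\rangle
=\langle P_{2t}\one_B,\one_Z\rangle\ge\frac{\mu(B)}2.$$
At most $\mu(B)/4$ of this integral comes from $M\setminus KB$, so
$\int_{KB}v\,d\mu\ge\mu(B)/4$.

Let $\delta\in(0,1/8)$, to be fixed below, and write $B_y\equiv B(y,\delta r)$. We cover dilates
of $B$ by such balls with bounded overlap. The lower bound for $\int_{KB}v\,d\mu$ gives
$\theta=\theta(\eta)\in(0,1/2)$ and $y_0\in KB$ such that $\{v>\theta\}$ occupies at least the
fraction $\theta$ of $B_{y_0}$. The upper bound for $\int_Mv\,d\mu$ and \eqref{2.1} give
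$K'=K'(\eta)\ge K$ and $y'\in K'B$ such that $\{v>\theta/2\}$ occupies less than the fraction
$\theta$ of $B_{y'}$. Neither $\theta$ nor $K'$ depends on $\delta$.

Along a minimizing geodesic, choose points $y_0,y_1,\dots,y_\ell=y'$ with
$d(y_i,y_{i+1})\le\delta r$ and $1\le\ell\ls K'/\delta$. Put
$\theta_i\equiv\theta[1-i/(2\ell)]$. For some $i$, the set $\{v>\theta_i\}$ occupies at least the
fraction $\theta$ of $B_{y_i}$, while $\{v>\theta_{i+1}\}$ occupies less than the fraction $\theta$
of $B_{y_{i+1}}$. Hence both $\{v>\theta_i\}$ and $\{v\le\theta_{i+1}\}$ occupy at least a
fraction $\kappa$ of $B'\equiv B(y_i,2\delta r)$, where $\kappa>0$ depends only on $\eta$.

Suppose that $\sigma_{B'}(t)>\eta(\kappa)$. Since $d(B,Z)\ge r$, one of the sets $B$ and $Z$ is
disjoint from $B(y_i,r/2)$. So \eqref{3.4} for $B'$ and the symmetry of $P_t$ give
$$\frac{\kappa\theta}2\le\langle v,\vp_{B'}\rangle
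\le\int_{M\setminus B(y_i,r/2)}P_t\vp_{B'}\,d\mu\le\frac{C(\eta)}{\log(1/(4\delta))}.$$
We fix $\delta=\delta(\eta)$ so small that this is impossible. Then
$\sigma_{B'}(t)\le\eta(\kappa)$, and Lemma \ref{l3.3} and \eqref{3.8} yield
$$\left(\frac\theta{2\ell}\right)^2\mu(B')\le\frac{4\mu(KB)}{\kappa^2\log(A/2)}.$$
As $\mu(KB)\le C(\eta)\mu(B')$, we conclude that $A\le C(\eta)$.
\end{proof}

\begin{lem}\label{l3.5}
There is $b>0$ such that, whenever $d(x,y)\le R$ and $0<r\le R$,
$$(r/R)^b\ls\frac{T(y,r)}{T(x,R)}\ls(R/r)^b.$$
\end{lem}

\begin{proof}
Call $B$ and $B'$ neighbors if $r_B/2\le r_{B'}\le2r_B$ and $d(x_B,x_{B'})\le r_B+r_{B'}$. Then
$\|\vp_B-\vp_{B'}\|_{H^1}\ls1$. For $t=T(B')$, (P3) and (P1) give $D_B(t)\le D_{B'}(t)+C\ls1$. By
Lemma \ref{l2.1}(ii), $P_t\vp_B$ has mass at least $1/2$ in a fixed dilate of $B$. So
$\sigma_B(2t)\gs1$ by \eqref{3.1}, and Lemma \ref{l3.4} gives $T(B')\ls T(B)$. Finally, the two
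balls in the statement are joined by a chain of $\ls1+\log(R/r)$ neighbors.
\end{proof}

So far, a small ball could still retain heat longer than the large balls around it. The next lemma
is the main step in excluding this.

\begin{lem}\label{l3.6}
There is $K\ge2$ such that, for every ball $B$, some ball $B'$ with $x_{B'}\in KB$ and
$r_{B'}\le Kr_B$ satisfies $T(B')\ge2T(B)$.
\end{lem}

\begin{proof}
Let $T=T(B)$, let $A\ge2$ be a large constant, and put $\Lambda\equiv(1+\log A)^4$, $s\equiv AT$
and
$$u\equiv(1+sL)^{-1}\vp_B=\int_0^\infty e^{-t}P_{ts}\vp_B\,dt.$$
Then $u$ is a density and $u\le1/\mu(B)$. By (P3) and Lemma \ref{l2.1}(ii),
\begin{equation}\label{3.5}
\int_{M\setminus K'B}u\,d\mu\ls\frac\Lambda{\log K'},\qquad K'\ge2.
\end{equation}

{\it Step 1. Choice of a level.} Let $\lambda_j\equiv2^j/\mu(B)$ and
$m_j\equiv\lambda_j\mu(\{u>\lambda_j\})$ for $j\in\mathbb Z$. By \eqref{3.5}, $u$ has mass at least
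$3/4$ in $K_1B$, where $K_1=e^{C\Lambda}$. So it has mass at least $1/2$ in the set where
$1/(4\mu(K_1B))<u\le1/\mu(B)$. This range contains $\ls\Lambda$ dyadic levels, and therefore
$\sup_jm_j\gs1/\Lambda$. The supremum is attained, since $m_j=0$ for $j\ge0$ and $m_j\to0$ as
$j\to-\infty$.

Fix a maximizing $j$, and let $F\equiv\{u>\lambda_j\}$ and $U\equiv\{u>\lambda_{j-1}\}$. Then
$\mu(U)\le2\mu(F)$. By \eqref{3.5}, there is $K_2=K_2(A)$ such that $F'\equiv F\cap K_2B$ satisfies
$\mu(F')\ge\mu(F)/2$. Testing the equation $u+sLu=\vp_B$ against
$\min\{(u-\lambda_{j-1})_+,\lambda_{j-1}\}$ gives
\begin{equation}\label{3.6}
\int_{\{\lambda_{j-1}<u<\lambda_j\}}|\nabla u|^2\,d\mu\le\frac{\lambda_{j-1}}s.
\end{equation}

{\it Step 2. Covering the level set.} Let $\kappa\in(0,1/2)$. For each point $y\in F'$ of density
one for $F'$, take the largest ball centered at $y$ of which $F'$ occupies at least the fraction
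$\kappa$. By \eqref{2.1}, its radius is at most $C(\kappa)K_2r_B$. Select disjoint balls $B_i$ of
this family such that the balls $5B_i$ cover almost all of $F'$. By maximality,
$$\frac{\mu(F)}2\le\sum_i\mu(F'\cap5B_i)\le C_1^3\kappa\sum_i\mu(B_i).$$
Take $\kappa=1/(16C_1^3)$, so that $\sum_i\mu(B_i)\ge8\mu(F)$. The balls of which $U$ occupies
more than half have total measure at most $2\mu(U)\le4\mu(F)$. We discard them. The remaining
balls have total measure at least $4\mu(F)$.

{\it Step 3. Conclusion.} Suppose that $T(B_i)\le2T$ for all $i$. By Lemma \ref{l3.4},
$\sigma_{B_i}(CT)\le\eta(\kappa)$. Lemma \ref{l3.3}, applied to $F'\cap B_i$ and $B_i\setminus U$,
and \eqref{3.6} give $\lambda_j^2\mu(F)\ls T\lambda_j/s$. This says that $m_j\ls1/A$, which
contradicts $m_j\gs1/\Lambda$ if $A$ is a large enough constant. So some $B_i$ has the required
property, with $K=C(\kappa)K_2(A)$.
\end{proof}

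\begin{thm}\label{t3.1}
There are $b\ge a>0$ such that, for all $x\in M$ and $0<r\le R$,
$$(R/r)^a\ls\frac{T(x,R)}{T(x,r)}\ls(R/r)^b.$$
Moreover, $T(x,r)\sim T(y,r)$ when $d(x,y)\le r$.
\end{thm}

\begin{proof}
By Lemma \ref{l3.5}, only the lower bound for $R\ge2r$ remains to be proved. Starting from
$B(x_0,r_0)=B(x,r)$, Lemma \ref{l3.6} gives balls $B(x_k,r_k)$ with
$$d(x_k,x_{k+1})\le Kr_k,\qquad r_{k+1}\le Kr_k,\qquad T(x_k,r_k)\ge2^kT(x,r).$$
If $\sum_kr_k$ were finite, the points $x_k$ would converge, and Lemma \ref{l3.1} would give
$T(x_k,r_k)\to0$. So there is a first index $m$ with $\sum_{k\le m}r_k\ge R$.

For $k\le m$, both $d(x,x_k)$ and $r_k$ are at most $KR$. Hence, by Lemma \ref{l3.5},
$2^kT(x,r)\ls(R/r_k)^bT(x,R)$. Let $k_0$ be the integer part of $\log_K(R/(2r))$. Then
$\sum_{k<k_0}r_k\le K^{k_0}r\le R/2$, and so
$$\frac R2\le\sum_{k=k_0}^mr_k\ls R\sum_{k\ge k_0}\left[\frac{T(x,R)}{2^kT(x,r)}\right]^{1/b}.$$
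Thus $T(x,R)\gs2^{k_0}T(x,r)$. This is the lower bound with $a=\log_K2$.
\end{proof}

\section{Characterizations of the Harnack inequality}\label{s4}

We first derive the heat kernel bounds from (P1), (P2) and (P3), and then prove the main theorems.

\subsection{Heat kernel estimates}\label{s4.1}

By Theorem \ref{t3.1}, the function $T(x,d(x,y))$, taken to be zero for $x=y$, is symmetric and
satisfies the triangle inequality up to constant factors. By Frink's lemma (see
\cite[Proposition 14.5]{he}), there are $\beta\ge2$ and a metric $\vr$ such that
\begin{equation}\label{4.1}
\vr(x,y)^\beta\sim T(x,d(x,y)).
\end{equation}
By Theorem \ref{t3.1} again, $\vr$ is quasisymmetric to $d$. Moreover, for every $\vr$-ball
$\wz B(y,r)$ there is a $d$-ball $B$ centered at $y$ such that, for all $K\ge1$,
\begin{equation}\label{4.2}
\wz B(y,r)\subset B,\qquad\mu(B)\sim\wz V(y,r),\qquad T(B)\sim r^\beta,\qquad
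cK^{\beta/b}B\subset\wz B(y,Kr).
\end{equation}

\begin{lem}\label{l4.1}
Let $0\le u\in W^{1,2}(M)$ and $\lambda,r>0$. Let $Y$ be the set of all $y$ such that
$u(y)\ge2\lambda$ and $\{u>\lambda\}$ occupies less than half of $\wz B(y,r)$. Then
$$\lambda^2\mu(Y)\ls r^\beta\int_{\{\lambda<u<2\lambda\}}|\nabla u|^2\,d\mu.$$
\end{lem}

\begin{proof}
Let $a_i\equiv\lambda(2-2^{-i/4})$ for $i\ge0$. Let $Y_i$ be the set of $y\in Y$ such that
$\{u>a_i\}$ occupies less than half of $\wz B(y,2^{-i}r)$, while $\{u>a_{i+1}\}$ occupies at least
half of $\wz B(y,2^{-i-1}r)$. By the Lebesgue differentiation theorem, the sets $Y_i$ cover almost
all of $Y$.

Choose a maximal disjoint family of balls $\wz B(y,2^{-i}r)$ with $y\in Y_i$. Their total measure
is $\gs\mu(Y_i)$. By \eqref{4.2} and Lemma \ref{l3.4}, we can apply Lemma \ref{l3.3} to the
enclosing $d$-balls, with levels $a_i<a_{i+1}$ and $t=C(2^{-i}r)^\beta$. This gives
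$$\lambda^2\mu(Y_i)\ls2^{i/2}(2^{-i}r)^\beta\int_{\{\lambda<u<2\lambda\}}|\nabla u|^2\,d\mu,$$
and we sum over $i$.
\end{proof}

\begin{lem}\label{l4.2}
{\rm(i)} The Faber-Krahn inequality \eqref{2.8} holds with $\nu=\beta/\wz n$.

{\rm(ii)} There is $\gamma>0$ with the following property. If $r>0$, $\delta\in(0,1)$ and
$\mu(E\cap\wz B(y,r))\le\delta\wz V(y,r)$ for all $y$, then
$$\int_E|u|^2\,d\mu\ls\delta^\gamma\left[r^\beta\ce(u)+\|u\|_2^2\right],\qquad u\in W^{1,2}(M).$$
\end{lem}

\begin{proof}
We may assume that $u\ge0$. For (i), let $r\equiv CR[\mu(U)/\wz V(x,R)]^{1/\wz n}$. If $C$ is
large, then $\wz V(y,r)>2\mu(U)$ for all $y\in U$. So the set $Y$ in Lemma \ref{l4.1} is
$\{u\ge2\lambda\}$, up to a null set. Summing over $\lambda=2^j$, $j\in\mathbb Z$, gives
$\|u\|_2^2\ls r^\beta\ce(u)$.

For (ii), let $r'\equiv\delta^{1/(2\wz n)}r/2$. Then
$\mu(E\cap\wz B(y,2r'))\ls\delta^{1/2}\wz V(y,r')$ for all $y$. Consider the set of points $y$ for
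which $\{u>\lambda\}$ occupies at least half of $\wz B(y,r')$. A maximal disjoint family of such
balls shows that this set meets $E$ in measure $\ls\delta^{1/2}\mu(\{u>\lambda\})$. With Lemma
\ref{l4.1}, we get
$$\lambda^2\mu(E\cap\{u\ge2\lambda\})\ls(r')^\beta\int_{\{\lambda<u<2\lambda\}}|\nabla u|^2\,d\mu
+\delta^{1/2}\lambda^2\mu(\{u>\lambda\}).$$
Again we sum over $\lambda=2^j$.
\end{proof}

We now pass from averaged information to an estimate that holds at every starting point.

\begin{lem}\label{l4.3}
The exit time estimate \eqref{2.9} holds for some $K_0$.
\end{lem}

\begin{proof}
Fix an integer $\ell\ge1$ so large that $J\equiv\lceil(32\ell)^\beta\rceil$ satisfies
$(J+1)2^{-\ell}\le1/8$. Constants in this proof may depend on $J$. Call a triple $(x,R,t)$
{\it bad} if $\pp_x(\tau_{\wz B(x,R)}\le t)>1/2$, and call $R/t^{1/\beta}$ its {\it ratio}. We must
show that the ratios of bad triples are bounded.

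{\it Step 1. Selection of a triple.} Let $(x,R,t)$ be bad. If $(y,R/(16\ell),t/J)$ is bad for some
$y\in\wz B(x,R)$, pass to this triple and repeat. Each step at least doubles the ratio.

The process stops. Otherwise we obtain bad triples $(x_k,R_k,t_k)$ with $R_k\to0$,
$t_k/R_k^\beta\to0$ and all $x_k$ in a compact set. By \eqref{4.1} and Lemma \ref{l3.1}, for large
$k$ the ball $\wz B(x_k,R_k)$ contains $B(x_k,c'R_k^{\beta/2})$, with $c'>0$ independent of $k$.
This contradicts \eqref{2.4}.

So it suffices to bound the ratio $K$ of a bad triple $(x,R,t)$ at which the process stops. Put
$h\equiv t/J$. To leave $\wz B(y,R/16)$, a continuous path must leave $\ell$ successive balls of
radius $R/(16\ell)$, each centered at the previous exit point. Hence, by the strong Markov
property,
\begin{equation}\label{4.3}
\pp_y(\tau_{\wz B(y,R/16)}\le h)\le2^{-\ell}\quad\text{for all }y\in\wz B(x,R/2).
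\end{equation}

{\it Step 2. Few points make a long move.} Let
$$E\equiv\left\{y\in M:\ \pp_y\left(\vr(X_h,y)>\frac R{4J}\right)>\frac1{8J}\right\},
\qquad r\equiv h^{1/\beta}.$$
Let $E'\equiv E\cap\wz B(z,r)$ have positive measure, and let $B$ be the $d$-ball given by
\eqref{4.2} for $\wz B(z,r)$. By (P3), $D_B(h)\ls1$. So (P1) and Lemma \ref{l2.1}(i) give
$$\|\vp_{E'}-P_h\vp_{E'}\|_{H^1}\ls1+\log\frac{\wz V(z,r)}{\mu(E')}.$$
On the other hand, $R\ge Kr$. Thus, for large $K$, the density $P_h\vp_{E'}$ has mass at least
$1/(8J)$ outside $\wz B(z,Kr/(8J))$. By \eqref{4.2} and Lemma \ref{l2.1}(ii), the left side above
is $\gs\log K$. Therefore $\mu(E\cap\wz B(z,r))\ls K^{-c}\wz V(z,r)$ for all $z$. By Lemma
\ref{l4.2}(ii), with a smaller $c>0$,
\begin{equation}\label{4.4}
\int_E|u|^2\,d\mu\ls K^{-c}\left[h\ce(u)+\|u\|_2^2\right],\qquad u\in W^{1,2}(M).
\end{equation}

{\it Step 3. The diffusion spends little time in $E$.} Let $\Omega\equiv\wz B(x,R)$, let
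$p^\Omega_s$ be its Dirichlet heat kernel, and put $g_s\equiv\mu(\Omega)p_s^\Omega(x,\cdot)$. By
Nash's argument (see \cite{g2,gh}), \eqref{2.8} implies $g_s\ls(R^\beta/s)^{1/\nu}$. In particular,
$g_{h/2}\ls K^{\beta/\nu}$. Let $q\equiv1+1/\log K$. Since $\|g_{h/2}\|_1\le\mu(\Omega)$, we get
$\|g_{h/2}\|_q^q\ls\mu(\Omega)$. The $L^q$ energy inequality
$$\|g_{s'}\|_q^q+\frac{4(q-1)}q\int_{h/2}^{s'}\ce(g_s^{q/2})\,ds\le\|g_{h/2}\|_q^q,
\qquad s'\ge h/2,$$
and \eqref{4.4} with $u=g_s^{q/2}$ now give
$$\frac1{t\mu(\Omega)}\int_{h/2}^t\int_Eg_s^q\,d\mu\,ds\ls K^{-c}\log K.$$
By H\"older's inequality,
\begin{equation}\label{4.5}
W\equiv\frac2h\int_{h/2}^t\pp_x(X_s\in E,\ \tau_\Omega>s)\,ds\ls(K^{-c}\log K)^{1/q}.
\end{equation}

{\it Step 4. Conclusion.} For $s\in[h/2,h]$, put $s_i\equiv s+ih$. Consider the following events
for the diffusion started at $x$, where $0\le i<J$:
\begin{itemize}
\item the path leaves $\wz B(x,R/16)$ during $[0,h]$;
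\item $X_{s_i}\in\wz B(x,R/2)$, and the path leaves $\wz B(X_{s_i},R/16)$ during $[s_i,s_{i+1}]$;
\item $\tau_\Omega>s_i$ and $\vr(X_{s_i},X_{s_{i+1}})>R/(4J)$.
\end{itemize}
If none of them occurs, then by induction $\tau_\Omega>s_i$ and
$\vr(x,X_{s_i})<R/16+iR/(4J)$ for all $i\le J$. In particular, $\tau_\Omega>t$. By \eqref{4.3},
the Markov property and the definition of $E$,
$$\frac12<\pp_x(\tau_\Omega\le t)\le(J+1)2^{-\ell}+\frac18
+\sum_{i=0}^{J-1}\pp_x(X_{s_i}\in E,\ \tau_\Omega>s_i).$$
Averaging over $s$, we find that $W\ge1/4$. By \eqref{4.5}, $K$ is bounded.
\end{proof}

\begin{thm}\label{t4.1}
Suppose that {\rm(P1)}, {\rm(P2)} and {\rm(P3)} hold. Then \eqref{2.5} and \eqref{2.6} hold for the
metric $\vr$ and the exponent $\beta$ in \eqref{4.1}.
\end{thm}

\begin{proof}
The upper bound \eqref{2.5} follows from Lemmas \ref{l4.2} and \ref{l4.3} and Theorem \ref{t2.2}.
By \eqref{2.5}, there is $K$ such that, for all $s>0$ and $\vr(x,y)\le s^{1/\beta}$, the density
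$p_s(y,\cdot)$ has mass at most $1/32$ outside $\wz B\equiv\wz B(x,Ks^{1/\beta})$.

For such $x$ and $y$, let $f\equiv p_s(x,\cdot)-p_s(y,\cdot)$ and
$f_1\equiv f\one_{\wz B}-(\int_{\wz B}f\,d\mu)\vp_{\wz B}$. Since $\int_Mf\,d\mu=0$, we have
$\|f-f_1\|_1\le1/8$. By \eqref{2.5} and \eqref{4.2}, $f_1$ is a bounded multiple of an atom on a
ball $B$ with $T(B)\ls s$. By Lemmas \ref{l3.2} and \ref{l3.4}, there is a constant $A$ such that
$\|P_{As}f_1\|_1\le1/8$.

Thus, for $t=(A+1)s$, we have $\|p_t(x,\cdot)-p_t(y,\cdot)\|_1\le1/4$. Consequently,
$g\equiv\min\{p_t(x,\cdot),p_t(y,\cdot)\}$ has mass at least $1/2$ in $\wz B(x,Kt^{1/\beta})$, and
$$p_{2t}(x,y)\ge\int_Mg^2\,d\mu\ge\frac1{4\wz V(x,Kt^{1/\beta})}.$$
This is \eqref{2.6}.
\end{proof}

\subsection{Coincidence of the Hardy spaces}\label{s4.2}

We can now prove the main theorem.

\begin{thm}\label{t4.2}
Let $M$ satisfy Assumptions {\rm(a)} and {\rm(b)}. The following are equivalent:

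{\rm(i)} $\hmax(M)=\hat(M)$;

{\rm(ii)} $M$ satisfies {\rm(PHI)};

{\rm(iii)} there is $p_0<1$ such that $\|f^+\|_p\sim\|f\|_{H^p_{\rm at}(M)}$ for all
$p\in(p_0,1]$ and $f\in L^1(M)$.
\end{thm}

\begin{proof}
That (i) implies (ii) follows from Proposition \ref{p3.1} and Theorems \ref{t4.1} and \ref{t2.1}.
Clearly (iii) implies (i).

To deduce (iii) from (ii), we follow the argument given in \cite{dp} for Gaussian bounds. Let
$$\fm(x,y)\equiv\wz V(x,\vr(x,y))+\wz V(y,\vr(x,y)).$$
This quasi-metric has balls of measure comparable to their radii, and defines the spaces
$H^p_{\rm at}(M)$. The function $t\mapsto1/p_t(x,x)$ is an increasing homeomorphism of
$(0,\infty)$, and is comparable to $\wz V(x,t^{1/\beta})$ by Theorem \ref{t2.1}. Set
$k(r,x,y)\equiv p_t(x,y)$, where $t=t(x,r)$ is determined by $r=1/p_t(x,x)$. The maximal function
of $k$ is exactly $f^+$, so it suffices to check the hypotheses of Theorem \ref{t2.3}.

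We have $k(r,x,x)=1/r$. Put $w\equiv1+\fm(x,y)/r$. By doubling and reverse doubling, $w$ lies
between two positive powers of $1+\vr(x,y)/t^{1/\beta}$, up to constants, and
$\wz V(y,t^{1/\beta})\gs rw^{-C}$. So \eqref{2.5} gives $k(r,x,y)\le C(N)r^{-1}w^{-N}$ for every
$N$. Now let $\fm(y,z)\le crw$ with $c$ small. Then the same bound holds for $k(r,x,z)$. Its
geometric mean with \eqref{2.7} gives
$$|k(r,x,y)-k(r,x,z)|\le C(N)r^{-1}w^{-N}\min\{1,\vr(y,z)/t^{1/\beta}\}^{\alpha/2}.$$
By doubling, the minimum is $\ls[\fm(y,z)/\wz V(y,t^{1/\beta})]^{1/\wz n}
\ls[w^C\fm(y,z)/r]^{1/\wz n}$. Hence Theorem \ref{t2.3} applies with $\gamma=\alpha/(2\wz n)$.
\end{proof}

The area function has the scaling $t=r^2$ built into its definition, and it detects the classical
Harnack inequality.

\begin{thm}\label{t4.3}
Let $M$ satisfy Assumptions {\rm(a)} and {\rm(b)}. The following are equivalent:

{\rm(i)} $H^1_L(M)=\hat(M)$;

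{\rm(ii)} for all balls $B$ and all $u\in W^{1,2}(B)$,
$$\int_B|u-\langle u,\vp_B\rangle|^2\,d\mu\ls r_B^2\int_B|\nabla u|^2\,d\mu;$$

{\rm(iii)} for all $x,y\in M$ and $t>0$,
$$\frac{e^{-Cd(x,y)^2/t}}{V(x,\sqrt t)}\ls p_t(x,y)\ls\frac{e^{-c\,d(x,y)^2/t}}{V(x,\sqrt t)}.$$
\end{thm}

\begin{proof}
The equivalence of (ii) and (iii) is the theorem of Grigor'yan and Saloff-Coste \cite{g1,sc}. If
(iii) holds, then $\hmax(M)=\hat(M)$ by Theorem \ref{t4.2}, and $H^1_L(M)=\hmax(M)$ by
\cite{hlmmy,sy}. This gives (i); see also \cite{amr}.

Suppose that (i) holds. By Proposition \ref{p3.2}, Theorem \ref{t4.1} applies, and \eqref{4.1}
becomes $\vr^\beta\sim d^2$. Thus $p_t(x,x)\ls1/V(x,\sqrt t)$ for all $x$ and $t$, and
$p_t(x,y)\gs1/V(x,\sqrt t)$ when $d(x,y)\le c\sqrt t$. On a doubling manifold, the first estimate
implies the Gaussian upper bound (see \cite{g2}). The second implies the Gaussian lower bound by
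the usual chaining along a geodesic.
\end{proof}

\begin{cor}\label{c4.1}
Suppose that $M$ satisfies Assumptions {\rm(a)} and {\rm(b)} and that $\hmax(M)=\hat(M)$.

{\rm(i)} The elliptic Harnack inequality holds on $M$, uniformly over all balls. In particular,
positive harmonic functions on $M$ are constant.

{\rm(ii)} Let $M'$ be the same manifold with a smooth metric and a smooth measure comparable to
those of $M$. Then $\hmax(M')=\hat(M')$. In particular, $\hmax(M')=\hmax(M)$.
\end{cor}

\begin{proof}
For (i), apply (PHI) to solutions that do not depend on time.

For (ii), we use the theorem of Grigor'yan, Hu and Lau \cite{ghl}; see also \cite{bbk}. It states
that \eqref{2.5} and \eqref{2.6} together are equivalent to a Poincar\'e inequality and a cutoff
Sobolev inequality on $\vr$-balls with exponent $\beta$. Both inequalities persist when $d\mu$ and
$|\nabla u|^2\,d\mu$ are replaced by comparable measures. So $M'$ satisfies (PHI) with the same
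$\vr$ and $\beta$, and Theorem \ref{t4.2} applies to $M'$. The two atomic spaces correspond under
multiplication by the density $d\mu/d\mu'$, and they are equal when $\mu'=\mu$. We understand the
last assertion of (ii) with this identification.
\end{proof}

\subsection{Some examples}\label{s4.3}

(i) A manifold that is bi-Lipschitz equivalent to a complete non-compact manifold of nonnegative
Ricci curvature is doubling and satisfies the Poincar\'e inequality \cite{sc}. The three spaces of
Definition \ref{d2.1} then coincide.

(ii) There are doubling manifolds, modeled at large scales on fractals such as the Sierpi\'nski
gasket, on which the parabolic Harnack inequality holds with time scale $\max\{r^2,r^\beta\}$ for
some $\beta>2$; see \cite{bbk}. They satisfy (PHI) with $\vr=\max\{d^{2/\beta},d\}$, but not
Theorem \ref{t4.3}(iii). On them $\hmax(M)=\hat(M)$, while $H^1_L(M)\ne\hat(M)$. So the change of
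metric in Theorem \ref{t4.2} cannot be dispensed with.

(iii) The connected sum of two copies of $\rr^N$, $N\ge3$, is doubling and carries non-constant
bounded harmonic functions. So neither $\hmax(M)$ nor $H^1_L(M)$ equals $\hat(M)$; compare
\cite{cly}.

(iv) Let $M=\rr$ with the doubling measure $d\mu=(1+x^2)^{\theta/2}\,dx$, where $\theta>-1$. If
$\theta<1$, the density is an $A_2$ weight, the Poincar\'e inequality holds, and the three spaces
coincide. If $\theta\ge1$, let $s(x)\equiv\int_0^x(1+y^2)^{-\theta/2}\,dy$. The functions
$s+s(R)$ are positive and harmonic on $(-R,R)$, and they violate the elliptic Harnack inequality
as $R\to\infty$. Hence $\hmax(M)=\hat(M)$ exactly when $\theta<1$. For $\theta=1$, the equality
fails although every positive harmonic function on $M$ is constant.

\end{document}
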